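# Just-infinite group $C^*$-algebras with perforation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The full $C^*$-algebra of an infinite group is never simple, but it can be just-infinite, and it can become simple when twisted by a 2-cocycle. We show that the simple nuclear $C^*$-algebras arising in these two ways need not be classifiable. We construct a finitely generated simple amenable group $H$ and a cocycle $\sigma$ with values $\pm1$ such that the augmentation ideal of $C^*(H)$ and the twisted group $C^*$-algebra $C^*(H,\sigma)$ are both simple and both have perforated $K_0$-groups. Neither algebra has strict comparison, is $\mathcal Z$-stable, or has finite nuclear dimension.

Moreover, $C^*(H,\sigma)$ has uncountably many extremal traces. Hence the theorem that a simple reduced group $C^*$-algebra has a unique trace does not extend to the twisted setting.

## 1. Introduction

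A $C^*$-algebra of infinite dimension is called *just-infinite* when each of its non-zero closed two-sided ideals has finite codimension. Grigorchuk, Musat and Rørdam [12] introduced this notion and asked what such algebras can be obtained from groups. They proved that $H$ must be amenable if $C^*(H)$ is just-infinite. The smallest possible ideal lattice occurs when the augmentation ideal $I(H)$ is the only non-trivial ideal, and $I(H)$ is then a simple nuclear $C^*$-algebra. The groups with just-infinite full $C^*$-algebra found in [12], and by Belyaev, Grigorchuk and Shumyatsky [3], are locally finite, so their $C^*$-algebras are AF. It was suggested in [12, Section 7] that finitely generated groups might give $C^*$-algebras of a new kind.

Another way to remove the trivial representation is to twist by a 2-cocycle. The simple algebras obtained from groups, with or without a twist, have a strong record of regularity. Irreducible representations of finitely generated nilpotent groups generate classifiable $C^*$-algebras [9]. A simple reduced group $C^*$-algebra has a unique trace [4], and all its twists are simple with a unique trace [5]. Strict comparison has been proved for large classes of reduced group $C^*$-algebras [1, 15] and of their twists [16]. See also [7] for recent constructions of classifiable algebras from amenable groups. Whether simplicity of a reduced twisted group $C^*$-algebra forces uniqueness of its trace was left open in the work of Bédos and Omland [2].

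Our aim is to show that Villadsen's perforation phenomenon [20] occurs in this setting. In Theorem 3.1 we obtain a finitely generated simple amenable group $H$ and a cocycle $\sigma$ for which $C^*(H)$ is just-infinite, $C^*(H,\sigma)$ is simple, and the $K_0$-groups of $I(H)$ and $C^*(H,\sigma)$ are not weakly unperforated. Both algebras have uncountably many extremal traces. To our knowledge, this is the first simple reduced twisted group $C^*$-algebra without strict comparison, the first one without a unique trace, and the first simple augmentation ideal which is not $\mathcal Z$-stable.

Simple *quotients* of group $C^*$-algebras with perforation were already known: the crossed products of Giol and Kerr [10] are quotients of algebras of the form $C^*(\mathbb Z^n\wr\mathbb Z)$. Here we may not pass to a quotient. All non-trivial unitary representations of $H$ must be weakly equivalent, while $H$ must still have finite dimensional approximate representations depending on so many parameters that a Chern class obstruction survives.

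Section 3 contains the main theorem and a criterion for just-infiniteness. In Section 4 we study amenable groups acting on infinite chains of finite blocks, and in Section 5 we obtain a double cover of $H$ as a limit of such groups. Most of each block is occupied by *sites*, at which the action can be twisted by independent characters. A small part, cut from an action on tuples of points, is responsible for simplicity. Traces and $K$-theory are treated in Section 6.

Several ingredients have precedents. The Chern class argument is Villadsen's. Adding a small proportion of large orbits at each stage is analogous to his use of point evaluations, and to the almost diagonal limits of alternating groups studied by Thomas and Tucker-Drob [18]. Joining coset diagrams to produce alternating groups goes back to Higman and Conder [6]. Preserving Følner sets along a convergent sequence of marked groups is a standard device; see, e.g., [14]. The first infinite finitely generated simple amenable groups were found by Juschenko and Monod [13].

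## 2. Preliminaries

All groups are countable and discrete, and ideals of $C^*$-algebras are closed and two-sided.

### 2.1 Central involutions and twisted group $C^*$-algebras

If $\varepsilon$ is a central element of order two in a group $G$, then
$$C^*(G)=C^*_+(G)\oplus C^*_-(G),\qquad C^*_\pm(G)=\tfrac12(1\pm\varepsilon)C^*(G).$$
Put $H=G/\langle\varepsilon\rangle$, and let $\sigma\colon H\times H\to\{\pm1\}$ be a cocycle defining the extension. Then $C^*_+(G)\cong C^*(H)$ and $C^*_-(G)\cong C^*(H,\sigma)$. The canonical trace $\tau_\pm$ on $C^*_\pm(G)$ takes the value $\pm1$ at $\varepsilon$ and vanishes on $G\setminus\langle\varepsilon\rangle$. When $G$ is amenable, these algebras agree with their reduced versions, and $\tau_\pm$ is faithful.

### 2.2 Perforation

An element of $K_0(\mathcal A)$ is *positive* if it is the class of a projection in a matrix algebra over $\mathcal A$. We denote the Jiang–Su algebra by $\mathcal Z$.

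**Proposition 2.1.** *Let $e$ be a projection in a separable simple $C^*$-algebra $\mathcal A$, such that $e\mathcal Ae$ has a tracial state. Suppose that $x\in K_0(e\mathcal Ae)$ is not positive, while $nx$ is the class of a non-zero projection for some $n\ge2$. Then $\mathcal A$ is not $\mathcal Z$-stable, and its nuclear dimension is infinite.*

*Proof.* The trace is faithful, so $nx\ne0$. Thus $K_0(e\mathcal Ae)$ is not weakly unperforated, and in particular $e\mathcal Ae$ is not a matrix algebra. A unital simple $\mathcal Z$-stable $C^*$-algebra has weakly unperforated $K_0$-group [11]. A unital separable simple infinite dimensional $C^*$-algebra of finite nuclear dimension is $\mathcal Z$-stable [21]. Finally, $\mathcal Z$-stability and finite nuclear dimension pass to hereditary subalgebras [19, 22]. ∎

Let $d\ge1$. Choose a line bundle on $\mathbb T^2$ whose first Chern class generates $H^2(\mathbb T^2;\mathbb Z)$, and let $L_1,\dots,L_d$ be its pull-backs to $\mathbb T^{2d}=(\mathbb T^2)^d$. The element
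$$x_d=[L_1]+\dots+[L_d]-(d-1)\in K^0(\mathbb T^{2d})\tag{2.1}$$
has virtual rank one. The next lemma is a version of the argument in [20].

**Lemma 2.2.**

1. *$dx_d$ is the class of a vector bundle of rank $d$.*
2. *Let $j,N\ge1$ and $r\ge0$ be integers with $j(N+r)<dN$. Then*
$$j\,(\mathrm{pr}_1^*x_d+\dots+\mathrm{pr}_N^*x_d+r)\in K^0\big((\mathbb T^{2d})^N\big)$$
*is not the class of a vector bundle.*

*Proof.* (1). Since $([L_i]-1)^2=0$, we have $[L_i^{\otimes d}]=d[L_i]-(d-1)$. Summing over $i$ gives $dx_d$.

(2). The total Chern class of this element is $\prod_{i=1}^{dN}(1+y_i)^j=\prod_{i=1}^{dN}(1+jy_i)$, where $y_i$ generates the second cohomology of the $i$th copy of $\mathbb T^2$. Hence its Chern class $c_{dN}=j^{dN}y_1\cdots y_{dN}$ is non-zero. A vector bundle representing it would have rank $j(N+r)<dN$, which is impossible. ∎

### 2.3 Permutation groups

We use three classical facts; see [8, Section 3.3].

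- **(P1)** (Neumann's lemma.) If all orbits of a group action are infinite, and $T,T'$ are finite sets of points, then $gT\cap T'=\emptyset$ for some $g$.
- **(P2)** If the supports of two permutations meet in exactly one point, their commutator is a 3-cycle. A family of 3-cycles whose supports form a connected hypergraph generates the finitary alternating group on the union of the supports.
- **(P3)** (Jordan.) A finite primitive permutation group containing a 3-cycle contains the alternating group.

## 3. Just-infinite group $C^*$-algebras: The main result

**Theorem 3.1.** *For each integer $k\ge1$ there are an infinite, finitely generated, simple, amenable group $H$ and a 2-cocycle $\sigma\colon H\times H\to\{\pm1\}$ such that:*

1. *The augmentation ideal $I(H)$ is the only non-trivial ideal of $C^*(H)$. In particular, $I(H)$ is simple and $C^*(H)$ is just-infinite.*
2. *$C^*(H,\sigma)=C^*_r(H,\sigma)$ is simple.*

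*Moreover, if $\mathcal A$ is either $I(H)$ or $C^*(H,\sigma)$, then:*

3. *$\mathcal A$ has uncountably many extremal tracial states.*
4. *There is $x\in K_0(\mathcal A)$ such that $2kx$ is the class of a non-zero projection, while none of $x,2x,\dots,kx$ is positive.*
5. *$\mathcal A$ does not have strict comparison of projections, is not $\mathcal Z$-stable, and has infinite nuclear dimension.*

In the terminology of [12, Theorem 3.10], the algebra $C^*(H)$ is just-infinite of type $(\beta)$, with primitive ideal space $Y_1$. The theorem is proved in Section 6. Its first two parts will follow from the criterion below.

**Proposition 3.2.** *Let $G$ be an amenable group with a central element $\varepsilon$ of order two. Assume that:*

- **(a)** *each element of $G\setminus\langle\varepsilon\rangle$ has normal closure $G$;*
- **(b)** *whenever $g_0=1,g_1,\dots,g_j\in G$ are pairwise distinct modulo $\langle\varepsilon\rangle$, there are an odd prime $q>j+1$ and a subgroup $S\cong\mathrm{Alt}(q+2)$ of $G$ such that the subgroups $g_iSg_i^{-1}$, $0\le i\le j$, commute pairwise.*

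*Then $H=G/\langle\varepsilon\rangle$ is infinite and simple, $I(H)$ is the only non-trivial ideal of $C^*(H)$, and $C^*_-(G)$ is simple.*

*Proof.* The group $H$ is infinite, since otherwise (b), applied to a set of coset representatives, would give a subgroup larger than $G$. It is simple by (a).

Let $\pi$ be a unital representation of $C^*_\pm(G)$ in which $G$ acts non-trivially. It suffices to show that $\pi$ is faithful. Take $g_0,\dots,g_j$, $q$ and $S$ as in (b). Let $c\in S$ be a $q$-cycle, and put $c_i=g_icg_i^{-1}$. By (a), $\pi(c)\ne1$. The unitaries $\pi(c_i)$ commute and have order $q$, so there is a unit vector $\xi$ with
$$\pi(c_i)\xi=\zeta_i\xi\quad(0\le i\le j),\qquad \zeta_0\ne1 .$$

In $\mathrm{Alt}(q+2)$, a $q$-cycle is conjugate to each of its non-trivial powers. Replacing $\xi$ by $\pi(s)\xi$ for a suitable $s\in S$, we can therefore change $\zeta_0$ to any primitive $q$th root of unity, without changing $\zeta_1,\dots,\zeta_j$. As $q-1>j$, we may assume that $\zeta_0\notin\{\zeta_1,\dots,\zeta_j\}$. For $i\ge1$, the vectors $\pi(g_i)\xi$ and $\xi$ are now eigenvectors of $\pi(c_i)$ with the distinct eigenvalues $\zeta_0$ and $\zeta_i$. Hence $\langle\pi(g_i)\xi,\xi\rangle=0$.

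It follows that $\tau_\pm$ is a weak$^*$ limit of vector states of $\pi$, so it vanishes on $\mathrm{Ker}(\pi)$. Since $\tau_\pm$ is faithful, $\mathrm{Ker}(\pi)=0$. ∎

## 4. Groups associated with chains of finite blocks

Fix $k\ge1$. Put $d=2k$ and $A=\mathbb Z^{2d}\times\mathbb Z/3\mathbb Z$, written multiplicatively.

### 4.1 Signed sets and sites

Let $n\ge6$ be even, and let $M$ be either $\{\pm1\}$ or $\{\pm1\}\times A$. Set
$$Q_n(M)=\{(m_1,\dots,m_n)\in M^n : m_1\cdots m_n=1\}\rtimes\mathrm{Alt}(n),\qquad Q_n=Q_n(\{\pm1\}).$$
This group acts on $\{1,\dots,n\}\times M$ as a subgroup of the wreath product, and $(-1,\dots,-1)$ is a central involution in it. It is perfect. Indeed, the tuple with entries $m,m^{-1}$ at positions $i,j$, and $1$ elsewhere, is the commutator of the analogous tuple for positions $i,l$ with a 3-cycle that fixes $l$ and sends $i$ to $j$.

Define
$$B=Q_6(\{\pm1\}\times A)\times Q_8,\qquad D=Q_{62}\times Q_8,\qquad F=B*_{\langle\varepsilon\rangle}D,$$
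where, in each of $B$ and $D$, the element $\varepsilon$ is the product of the two central involutions just described. Then $F$ is finitely generated and perfect, and $\varepsilon$ is central in $F$. All the groups we construct are quotients of $F$.

A *signed set* for $B$, $D$ or $F$ is a set $X$ with an action of that group in which $\varepsilon$ has no fixed points. Its *base* is $X/\langle\varepsilon\rangle$, and $\deg X$ is the cardinality of the base. A finite signed set has even degree. To see this, consider the representation on the $(-1)$-eigenspace of $\varepsilon$ in $\ell^2(X)$. It has dimension $\deg X$, and its determinant is trivial because the group is perfect.

The group $B$ acts through its first factor on $\Omega=\{1,\dots,6\}\times\{\pm1\}$ and on $\Omega\times A$. A *site* is a $B$-orbit together with an identification of it with $\Omega$. Each signed $F$-set $X$ will come with a specified, possibly empty, set $\Sigma$ of pairwise disjoint sites. We write $N(X)$ for their number.

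Let $F$ act on
$$X^\sharp=X\times\bigoplus_{\Sigma}A$$
as follows. If $y$ lies in the site $s$, then $B$ acts on $(y,\alpha)$ by acting on the pair $(y,\alpha_s)\in\Omega\times A$ and leaving the other coordinates of $\alpha$ unchanged. In all remaining cases, $B$ and $D$ act on $y$ alone.

The abelian group $\langle\varepsilon\rangle\times\bigoplus_\Sigma A$ commutes with $F$ and acts simply transitively on each fibre of the map from $X^\sharp$ to the base. Consequently:
$$\text{the stabilizer in $F$ of a base point acts on its fibre as an abelian group.}\tag{4.1}$$

We say that $X$ *satisfies* a subset $R\subseteq F$ if $R$ acts trivially on $X^\sharp$.

For each $g\in F$, fix a factorization $g=h_n\cdots h_1$ with $h_i\in B\cup D$. The *$g$-trajectory* of $y\in X$ is the sequence $y,h_1y,h_2h_1y,\dots,gy$. Whether $g$ fixes the points $(y,\alpha)$ is determined by this trajectory and the sites it visits. If it does fix them, this remains true when some sites are removed from $\Sigma$.

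### 4.2 Blocks

**Definition 4.1.** A *block* is a finite set $U$ with a fixed-point-free involution $\varepsilon$, together with:

- two points $l,r$ in different $\varepsilon$-orbits; these two orbits are the *ends* of $U$;
- an action of $B$ on $U\setminus\{l,\varepsilon l\}$ and an action of $D$ on $U\setminus\{r,\varepsilon r\}$, both extending $\varepsilon$;
- a specified set of sites.

We require that any two points of $U$ can be joined by a chain of $B$-orbits and $D$-orbits.

The *concatenation* $UV$ is the block obtained by identifying $r,\varepsilon r\in U$ with $l,\varepsilon l\in V$. The *closure* $\overline U$ is obtained by identifying the two ends of $U$ in the same way. It is a finite transitive signed $F$-set. We put $\deg U=\deg\overline U$ and $N(U)=N(\overline U)$. Both quantities are additive under concatenation.

Conversely, a finite transitive signed $F$-set can be *cut* at any point $y$. One replaces $y,\varepsilon y$ by new points $r,\varepsilon r$ in their $B$-orbit, and by new points $l,\varepsilon l$ in their $D$-orbit.

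**Lemma 4.2.** *Cutting a finite transitive signed $F$-set produces a block.*

*Proof.* Each point is joined to $l$ or to $r$. Suppose that the component of $r$ does not contain $l$. This component is then a signed $B$-set, and removing $r,\varepsilon r$ from it leaves a signed $D$-set. Their degrees differ by one, although both are even. ∎

A bi-infinite concatenation of blocks is a transitive signed $F$-set, which we call a *line*. For blocks $U,W$, put
$$L(U,W)=\cdots UUU\,W\,UUU\cdots,$$
and let $G(U,W)$ be the image of $F$ in the permutation group of $L(U,W)^\sharp$.

Each step of a trajectory takes place within one block. Thus, in a line or in the closure of a concatenation, a $g$-trajectory meets a string of consecutive blocks whose length is bounded in terms of $g$ alone. We refer to this fact as *locality*.

### 4.3 The group of a line

We call a pair of blocks $(U,W)$ *good* if $\deg U=2p$ for an odd prime $p$ not dividing $\deg W$, and $F$ acts on the base of $\overline U$ as the alternating group. For a good pair, Dirichlet's theorem shows that
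$$\deg(U^mW)=2\big(mp+\tfrac12\deg W\big)\ \text{ is twice a prime for infinitely many }m.\tag{4.2}$$

**Proposition 4.3.** *Let $(U,W)$ be a good pair, and let $Y$ be the base of $\overline U$.*

1. *$G(U,W)$ is amenable.*
2. *If $g\in F$ acts non-trivially on $Y$, then its image normally generates $G(U,W)$.*
3. *Suppose that $g_0,\dots,g_j\in F$ send some $u\in Y$ to pairwise distinct points. For each odd $n\ge5$, there is a subgroup $S\cong\mathrm{Alt}(n)$ of $G(U,W)$ such that the subgroups $g_iSg_i^{-1}$ commute pairwise.*
4. *The pair $(U^mW,U)$ is good for infinitely many $m$.*

The proof requires some notation and two lemmas. The base of the periodic line $\cdots UUU\cdots$ is $\mathbb Z\times Y$. The group $F$ acts on it transitively, through a subgroup $\Delta_\infty$ of $\mathbb Z^Y\rtimes\mathrm{Alt}(Y)$. The subgroup $\Lambda=\Delta_\infty\cap\mathbb Z^Y$ has finite index in $\Delta_\infty$, so it is non-zero. Since $F$ is perfect, $\Lambda$ consists of vectors with coordinate sum zero. The group $\mathrm{Alt}(Y)$ acts irreducibly on the sum-zero subspace of $\mathbb Q^Y$, so $\Lambda$ spans that subspace.

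Let $O$ be the base of $L(U,W)$, and let $\Delta$ be the permutation group induced by $F$ on $O$. Apart from finitely many points, we identify $O$ with $\mathbb Z\times Y$, and we say that $(i,u)$ has *type* $u$. By locality, each $g\in F$ acts on all but finitely many points of $O$ as it does on $\mathbb Z\times Y$. We obtain surjections
$$G(U,W)\longrightarrow\Delta\longrightarrow\Delta_\infty\longrightarrow\mathrm{Alt}(Y).\tag{4.3}$$
The first kernel is abelian by (4.1). The second is the locally finite group $\Delta_0$ of finitely supported elements of $\Delta$. The third is $\Lambda$.

**Lemma 4.4.** *For each non-empty finite set $T\subseteq O$, there is $g\in\Delta$ with $|gT\cap T|=1$.*

*Proof.* We may replace $T$ by any translate. Choose $t\in\Delta$ whose image in $\Delta_\infty$ is a vector $(t_u)\in\Lambda$ with pairwise distinct non-zero entries. A point far from $W$ moves to infinity under the iterates of $t$ or of $t^{-1}$. Hence only finitely many points have finite $t$-orbit, and by (P1) we may assume that $T$ contains none of them. There are then finite sets $J_u\subseteq\mathbb Z$ such that, for all large $n$,
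$$t^nT=\bigcup_{u\in Y}(J_u+nt_u)\times\{u\}.$$

Pick $u$ with $J_u\ne\emptyset$, and put $a=\max J_u-\min J_u$. By transitivity, some element of $\Delta_\infty$ translates $\mathbb Z\times\{u\}$ by $a$. Multiply it by a vector in $\Lambda$ which vanishes at $u$ and has all other entries of large absolute value. In this way we arrange that every other set $\mathbb Z\times\{v\}$ which it preserves is translated by more than the diameter of $J_v$. Let $g\in\Delta$ be a lift of the resulting element.

For large $n$, the element $g$ acts on $t^nT$ as its image in $\Delta_\infty$ does. The sets $gt^nT$ and $t^nT$ have exactly one common point of type $u$, and none of any other type fixed by $g$. If $gv\ne v$, then their points of type $gv$ lie within bounded distance of $nt_v$ and of $nt_{gv}$, respectively. They are therefore distinct for large $n$. ∎

**Lemma 4.5.** *For each $u\in Y$ there is an infinite set $T\subseteq O$ of points of type $u$ such that $\Delta$ contains every finitary even permutation supported on $T$.*

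*Proof.* We first show that $\Delta_0\ne1$. Otherwise $\Delta\cong\Delta_\infty$ is virtually abelian, hence finitely presented. By locality, the action of $F$ on the base of $\overline{U^mW}$ then factors through $\Delta_\infty$ for all large $m$. Use (4.2) to make its degree $2p'$, where $p'>|\mathrm{Alt}(Y)|$ is prime. The number of $\Lambda$-orbits divides both $2p'$ and $|\mathrm{Alt}(Y)|$, and it is not two, since $F$ is perfect. So the image of $\Lambda$ is transitive and abelian. It is therefore cyclic of order $2p'$ and self-centralizing. This makes the image of $F$ solvable and non-trivial, a contradiction.

Apply Lemma 4.4 to the support of a non-trivial element of $\Delta_0$. By (P2), $\Delta$ contains a 3-cycle. The supports of the 3-cycles in $\Delta$ form a hypergraph on $O$. Its components are permuted by $\Delta$ and have at least three points, so they are infinite by Lemma 4.4. One component thus contains infinitely many points of some type. Applying a suitable element of $\Delta$, we can take this type to be $u$. Now use (P2) again. ∎

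*Proof of Proposition 4.3.* (1) follows from (4.3).

(2). Let $K$ be the normal closure of $g$ in $G(U,W)$. It maps onto $\mathrm{Alt}(Y)$. Since $\Lambda$ is abelian and $F$ is perfect, it maps onto $\Delta_\infty$. Its image $K'$ in $\Delta$ therefore satisfies $K'\Delta_0=\Delta$ and has an infinite orbit. As $K'$ is normal and $\Delta$ is transitive, all orbits of $K'$ are infinite.

Given $a,b\in\Delta_0$, (P1) provides a $K'$-conjugate of $a$ whose support misses that of $b$. So $a$ and $b$ commute modulo $K'$. Hence $\Delta/K'$ is abelian, and thus trivial. The first kernel in (4.3) is abelian, so perfectness gives $K=G(U,W)$.

(3). Take $T$ as in Lemma 4.5. After removing finitely many points from $T$, we may assume that $g_iT$ consists of points of type $g_iu$, for each $i$. These sets are pairwise disjoint. It therefore suffices to find a copy of $\mathrm{Alt}(n)$ acting trivially on all fibres outside $T$.

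Choose five-element subsets $T_1,\dots,T_{n-1}$ of $T$, any two of which meet precisely in the same point $t_0$. Consider the preimage of $\mathrm{Alt}(T_i)$ in $G(U,W)$. Its commutator subgroup maps onto $\mathrm{Alt}(T_i)$, and it acts trivially on the fibres outside $T_i$, by (4.1). Pick $s_i$ in this commutator subgroup with $t_i:=s_it_0\ne t_0$.

For $i\ne i'$, a direct check shows that $s_is_{i'}s_i^{-1}s_{i'}^{-1}$ acts by
$$y\mapsto s_iy\mapsto s_{i'}y\mapsto y$$
for every $y$ in the fibre of $t_0$, and fixes all other points. Identify the fibre of $t_i$ with that of $t_0$ by means of $s_i$. These commutators then act as the 3-cycles $(t_0\,t_i\,t_{i'})$, with trivial action on the fibre coordinate. They generate a copy of $\mathrm{Alt}(n)$.

(4). Some element of $F$ acts on $O$ as a 3-cycle. By locality, it acts as a 3-cycle on the base of $\overline{U^mW}$ for all large $m$. Let the degree be $2p'$, with $p'>p$ prime. A 3-cycle preserves no partition into pairs. There is no invariant partition into two sets either, because $F$ is perfect. So the action is primitive. By (P3) and perfectness, its image is the alternating group. Finally, $p'$ does not divide $\deg U=2p$. ∎

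## 5. Construction of the group

### 5.1 Inserting new blocks

Fix a good pair $(U,V)$ and a finite set $E\subseteq F$ containing $\varepsilon$. Let $R$ be the set of elements of $E$ which are trivial in $G(U,V)$. Call a block $W$ *admissible* if $L(U,W)$ satisfies $R$. Thus $V$ is admissible. By locality, the periodic line $\cdots UUU\cdots$ also satisfies $R$. Choose $\ell$ such that every trajectory of an element of $R$, in any line or closure of a concatenation, meets fewer than $\ell$ blocks.

An *embedding* of a block into a signed $F$-set is an injective map which respects the actions of $B$ and $D$ wherever they are defined. Sites are disregarded here.

**Lemma 5.1.**

1. *Consider a line, or the closure of a concatenation, made of copies of $U$ and of admissible blocks. If each of the latter is preceded and followed by at least $\ell$ copies of $U$, then it satisfies $R$. In particular, $W_1U^\ell W_2$ is admissible whenever $W_1$ and $W_2$ are.*
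2. *Let $Z$ be a finite transitive signed $F$-set without sites which satisfies $R$, and let $U^\ell U^\ell$ be embedded in $Z$. Cutting $Z$ at the point where the two copies of $U^\ell$ are joined produces an admissible block.*

*Proof.* (1). A trajectory of an element of $R$ lies in a string of blocks which also occurs in $L(U,W)$ for some admissible $W$.

(2). Let $W$ be the resulting block. Around each end of $W$, the line $L(U,W)$ contains a copy of $U^\ell U^\ell$, with the sites in one half removed. A trajectory of an element of $R$ which meets that end stays in this copy, and agrees with a trajectory in the periodic line. A trajectory which meets neither end is a trajectory in the periodic line or in $Z$. Both of these satisfy $R$. ∎

The next lemma produces a single point moved by every element of $E\setminus R$. It rests on the following observation. When several points occupy corresponding positions in different strings of copies of $U$, they move in step. So the action on tuples contains long strings of copies of $U$, at which it can be cut.

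**Lemma 5.2.** *There are an admissible block $W$, with $(U,W)$ good, and a point $z\in W$ such that, for all $g\in E\setminus R$, the $g$-trajectory of $z$ avoids the ends of $W$ and $gz\ne z$.*

*Proof.* We first treat one element $g\in E\setminus R$. For large $m$, the set $C=\overline{U^mV}$ satisfies $R$, and $g$ moves a point $(y,1)$ of $C^\sharp$. Either $gy\ne y$, or $g$ changes the coordinate belonging to some site visited by the trajectory of $y$. Since $A$ is residually finite, $g$ also moves $(y,1)$ in a quotient $C\times\overline A$ of $C^\sharp$, where $\overline A$ is trivial in the first case, and is a finite quotient of the copy of $A$ belonging to that site in the second.

Let $Z$ be the orbit of $(y,1)$ in $C\times\overline A$, with no sites. It satisfies $R$ and maps onto $C$. If $m$ is large, then $C$ contains a string $U^{2\ell}$ disjoint from the blocks met by the trajectory. Over this string the $\overline A$-coordinate does not change, so the string lifts to $Z$. Lemma 5.1(2) gives an admissible block $W_g$ containing a $g$-trajectory which is not closed and avoids the ends.

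Concatenate the blocks $W_g$, $g\in E\setminus R$, separated by copies of $U^\ell$. If the resulting degree is divisible by $p=\frac12\deg U$, append $U^\ell V$. We obtain an admissible block $W_0$ such that $(U,W_0)$ is good. It contains points $y_1,\dots,y_j$ such that every $g\in E\setminus R$ moves at least one of them along a trajectory avoiding the ends. Since $\varepsilon$ is central, we may assume that they have distinct images in the base.

Now choose a large $m$ as in Proposition 4.3(4), and put $C=\overline{U^mW_0}$. Let $Z$ be the orbit of $z=(y_1,\dots,y_j)$ under the diagonal action on $C^j$, with no sites. It is a finite transitive signed $F$-set which satisfies $R$, and every $g\in E\setminus R$ moves $z$.

For any given $n$, if $m$ is large enough, there are embeddings $\iota_1,\dots,\iota_j\colon U^n\to C$ with pairwise disjoint images. Fix $y\in U^n$. The action on the base of $C$ is alternating, hence $j$-transitive. After replacing some of the maps $\iota_i$ by $\varepsilon\iota_i$, we therefore have $(\iota_1y,\dots,\iota_jy)\in Z$. Since $U^n$ is connected, $(\iota_1,\dots,\iota_j)$ is an embedding of $U^n$ into $Z$.

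The number of points on the $g$-trajectories of $z$, for $g\in E$, is bounded in terms of $E$ alone. For large $n$, some string $U^{2\ell}$ inside the embedded $U^n$ avoids all of them. Cut $Z$ in the middle of that string, and append $U^\ell V$ if the degree is divisible by $p$. By Lemma 5.1, the resulting block $W$ has the required properties. ∎

**Proposition 5.3.** *With $(U,V)$, $E$ and $R$ as above, suppose that $7N(U)>\deg U$. Then there is a good pair $(U',V')$ such that:*

1. *$7N(U')>\deg U'$;*
2. *both $L(U',V')$ and $\overline{U'}$ satisfy $R$;*
3. *some point of $\overline{U'}$ is moved by every element of $E\setminus R$;*
4. *an element of $E$ is trivial in $G(U',V')$ if and only if it belongs to $R$.*

*Proof.* Take $W$ from Lemma 5.2, and put $(U',V')=(U^mW,U)$, where $m\ge\ell$ is as in Proposition 4.3(4). Item (1) holds for large $m$, by additivity. Item (2) follows from Lemma 5.1(1). The point $z$ of Lemma 5.2 gives (3). Its copies in $L(U',V')$, together with (2), give (4). ∎

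### 5.2 The limit group

**Theorem 5.4.** *There is an amenable quotient $G=F/K$ in which $\varepsilon\ne1$ and conditions* (a) *and* (b) *of Proposition 3.2 hold. Moreover, $K$ is the union of an increasing sequence of finite sets $R_n$, and for each $n$ there is a finite signed $F$-set $X_n$ which satisfies $R_n$ and for which*
$$7N(X_n)>\deg X_n.\tag{5.1}$$

*Proof.* Take a signed set of degree $62$. Let $D$ act on it through the standard action of $Q_{62}$. Let $B$ act with nine sites and one orbit of degree $8$, on which it acts through $Q_8$. Cutting at any point gives a block $U_1$. Obtain $V_1$ similarly from the signed set of degree $8$ on which both $B$ and $D$ act through $Q_8$. The pair $(U_1,V_1)$ is good, with $p=31$, and $7N(U_1)=63>62$.

Fix finite sets $\{1\}\subseteq P_1\subseteq P_2\subseteq\cdots$ with union $F$, and fix a finite generating set of $F$. We recursively construct good pairs $(U_n,V_n)$, with groups $G_n=G(U_n,V_n)$, and an increasing sequence of finite sets
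$$E_n\supseteq\langle\varepsilon\rangle P_n^{-1}P_n .$$
Once $E_n$ has been chosen, we let $R_n$ be the set of its elements which are trivial in $G_n$. We then obtain $(U_{n+1},V_{n+1})$ from Proposition 5.3, and we put $X_n=\overline{U_{n+1}}$.

By Proposition 5.3(3), there is a base point $u$ of $X_n$ such that $gu\ne hu$ whenever $g,h\in P_n$ are distinct in $G_n/\langle\varepsilon\rangle$. Proposition 4.3 shows that the following statements hold in $G_{n+1}$:

- There is a $\frac1n$-Følner set for the fixed generating set.
- If $g\in P_n$ is non-trivial in $G_n/\langle\varepsilon\rangle$, then each generator is a product of conjugates of $g^{\pm1}$.
- If $g_0=1,g_1,\dots,g_j\in P_n$ are pairwise distinct in $G_n/\langle\varepsilon\rangle$, then there is a subgroup $S$ as in condition (b).

After choosing witnesses, these statements amount to finitely many assertions that a given element of $F$ is, or is not, trivial in $G_{n+1}$. We choose $E_{n+1}$ so that it also contains all these elements. This completes the recursion.

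By Proposition 5.3(4) and induction, for $m\ge n$ an element of $E_n$ is trivial in $G_m$ precisely when it lies in $R_n$. Therefore $K=\bigcup_nR_n$ is the set of elements of $F$ which are trivial in all but finitely many $G_m$. It is a normal subgroup, and $K\cap E_n=R_n$ for all $n$. In particular, $\varepsilon\notin K$, and all the assertions recorded above hold in $G=F/K$. Hence $G$ is amenable and satisfies (a) and (b). The statements about $X_n$ follow from Proposition 5.3(1) and (2). ∎

## 6. Traces and perforation

Let $G$, $R_n$ and $X_n$ be as in Theorem 5.4. Let $\Gamma_n$ be the quotient of $F$ by the normal closure of $R_n$. Then $G=\varinjlim\Gamma_n$, and the universal property of full group $C^*$-algebras gives
$$C^*_\pm(G)=\varinjlim C^*_\pm(\Gamma_n).\tag{6.1}$$

### 6.1 Families of finite dimensional representations

Embed $A$ into the first factor of $B$ by $a\mapsto(a,a^{-1},1,1,1,1)$. Let $w$ generate the subgroup $\mathbb Z/3\mathbb Z$ of $A$, and set
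$$\Theta=\{\chi\in\widehat A:\chi(w)=e^{2\pi i/3}\}\cong\mathbb T^{2d}.$$
This is a clopen subset of $\widehat A$, so $C(\Theta)$ is a direct summand of $C^*(A)=C(\widehat A)$. It contains neither the trivial character nor the complex conjugate of any of its elements.

Fix $n$, let $\Sigma$ be the set of sites of $X_n$, and put $N=N(X_n)$. Each tuple $\boldsymbol\chi=(\chi_s)\in\Theta^\Sigma$ is a character of $\bigoplus_\Sigma A$. It defines a unitary representation of $F$ on $\ell^2(X_n)$ by
$$g\,\delta_y=\boldsymbol\chi(\alpha)\,\delta_{gy},\qquad\text{where } g(y,1)=(gy,\alpha)\text{ in }X_n^\sharp .$$
This representation factors through $\Gamma_n$, because $X_n$ satisfies $R_n$. The two eigenspaces of $\varepsilon$ do not depend on $\boldsymbol\chi$, and each has dimension $\deg X_n$. We denote the corresponding subrepresentations by $\pi^\pm_{n,\boldsymbol\chi}$. They depend continuously on $\boldsymbol\chi$, and so they define unital $^*$-homomorphisms
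$$\pi_n^\pm\colon C^*_\pm(\Gamma_n)\longrightarrow M_{\deg X_n}\big(C(\Theta^N)\big).$$

The group $A$ fixes every point of a site, and the twisting takes place only in the sites. Hence
$$\pi^\pm_{n,\boldsymbol\chi}\big|_A=\bigoplus_{s\in\Sigma}\big(\chi_s\oplus\overline{\chi_s}\oplus1\oplus1\oplus1\oplus1\big)\ \oplus\ \rho^\pm_n,\tag{6.2}$$
where neither the decomposition nor the representation $\rho_n^\pm$ depends on $\boldsymbol\chi$. By (5.1),
$$\dim\rho^\pm_n=\deg X_n-6N<N.\tag{6.3}$$

### 6.2 The proof of Theorem 3.1

Put $H=G/\langle\varepsilon\rangle$, and let $\sigma$ be as in Section 2.1. The group $H$ is finitely generated and amenable. By Proposition 3.2, it is infinite and simple, and (1) and (2) hold. Below, the sign $+$ refers to $\mathcal A=I(H)\subseteq C^*_+(G)$, and the sign $-$ refers to $\mathcal A=C^*_-(G)$.

*Proof of* (3). Fix $\chi\in\Theta$, and take $\chi_s=\chi$ at every site. Regard the normalized traces of the representations $\pi^\pm_{n,\boldsymbol\chi}$ as traces on $C^*(F)$, and let $\tau_\chi$ be a weak$^*$ cluster point as $n\to\infty$. It takes the value $1$ on $K$ and the value $\pm1$ at $\varepsilon$. So it is a tracial state on $C^*_\pm(G)$.

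Each of these traces restricts to a probability measure on $\widehat A$. By (6.2) and (5.1), the $n$th measure gives the closed set $\{\chi\}$ mass greater than $1/7$. Thus the measure of $\tau_\chi$ gives it mass at least $1/7$.

Suppose that $C^*_\pm(G)$ had only countably many extremal tracial states. By Choquet's theorem, every tracial state would be a countable convex combination of them. Only countably many points of $\widehat A$ could then occur as atoms of the associated measures. This is a contradiction, as $\Theta$ is uncountable.

Finally, $C^*(H)$ is the unitization of $I(H)$. Its extremal tracial states, other than the trivial character, therefore restrict to distinct extremal tracial states on $I(H)$. ∎

*Proof of* (4). Consider the canonical $^*$-homomorphism $\varphi\colon C(\Theta)\subseteq C^*(A)\to C^*_\pm(G)$. Its image lies in $\mathcal A$, since the trivial character does not belong to $\Theta$. The projection $e=\varphi(1_\Theta)$ is non-zero, because $\tau_\chi(e)\ge1/7$.

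Let $x=\varphi_*(x_d)\in K_0(\mathcal A)$, with $x_d$ as in (2.1). By Lemma 2.2(1), the element $dx=2kx$ is the class of a projection. That projection has trace $d\,\tau_\chi(e)>0$, so it is non-zero.

Suppose that $jx$ is positive for some $1\le j\le k$. Then its image in $K_0(C^*_\pm(G))$ is positive. The group $K_0$ and its positive cone are continuous under inductive limits [17, Theorem 6.3.2]. So, by (6.1), the image of $jx_d$ in $K_0(C^*_\pm(\Gamma_n))$ is positive for some $n$. Applying $\pi_n^\pm$ and using (6.2), we conclude that
$$j\,(\mathrm{pr}_1^*x_d+\dots+\mathrm{pr}_N^*x_d+r)\in K^0(\Theta^N)$$
is the class of a vector bundle. Here $r$ is the number of characters in $\rho_n^\pm$ that belong to $\Theta$, counted with multiplicity. By (6.3), $j(N+r)<2kN=dN$. This contradicts Lemma 2.2(2). ∎

*Proof of* (5). The map $\varphi$ takes values in $e\mathcal Ae$, so we may regard $x$ as an element of $K_0(e\mathcal Ae)$. It is not positive there, while $dx$ is the class of a non-zero projection. Proposition 2.1 shows that $\mathcal A$ is not $\mathcal Z$-stable and has infinite nuclear dimension.

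Let $f$ be the image under $\varphi$ of a projection representing $L_1\oplus\dots\oplus L_d$. Every tracial state on $e\mathcal Ae$ takes the value $d$ at $f$, and the value $d-1$ at the direct sum of $d-1$ copies of $e$. The latter projection is not subequivalent to $f$, because $x=[f]-(d-1)[e]$ is not positive. So strict comparison fails. ∎

This completes the proof of Theorem 3.1.

**Remark 6.1.** The theorem can be phrased without cocycles. The finitely generated amenable group $G$ has a $C^*$-algebra with exactly six ideals. It is the direct sum of two just-infinite $C^*$-algebras, one of which is unital, simple, nuclear and not $\mathcal Z$-stable.

**Remark 6.2.** Uniqueness of the trace fails for non-amenable groups as well. Let $\mathbb F_2$ be the free group of rank two, and pull $\sigma$ back to $H\times\mathbb F_2$. The associated reduced twisted group $C^*$-algebra is $C^*(H,\sigma)\otimes C^*_r(\mathbb F_2)$. It is simple and has uncountably many extremal traces.

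Our obstruction requires the sites to have positive density, and this forces the existence of many traces. The method therefore does not apply to simple untwisted reduced group $C^*$-algebras, and it leaves the following question open.

**Question 6.3.** Let $H$ be an infinite amenable group, and suppose that $C^*(H,\sigma)$ is simple and has a unique tracial state. Must $C^*(H,\sigma)$ be $\mathcal Z$-stable?
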